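\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sec}{\operatorname{Sec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\pfstep}[1]{\smallskip\noindent\emph{#1.}}

\begin{document}

\title{Calabi--Yau metrics and Haefliger structures}
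\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wrinkling produces Haefliger structures with prescribed transverse geometry as long as the geometry is microflexible. K\"ahler--Einstein geometry is not: its equations are overdetermined and its solutions are real analytic.

We prove that it nevertheless satisfies the existence h-principle on open manifolds:
\begin{itemize}
\item Every almost complex structure is homotopic to a K\"ahler--Einstein structure with any given non-zero constant. It is homotopic to a Ricci-flat K\"ahler structure if and only if its real first Chern class vanishes.
\item Every $SU(n)$-structure is homotopic to a Calabi--Yau structure.
\end{itemize}
The periods of the holomorphic volume form cannot be prescribed freely. For manifolds of finite type and rational K\"ahler classes, we determine exactly which periods occur.
\end{abstract}
\maketitle

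\section{Introduction}

Haefliger \cite{Ha} reduced the construction of an integrable geometry on an open manifold to a lifting problem into a classifying space. Laudenbach and Meigniez \cite{LM} studied this problem for symplectic and contact structures. Fokma, del Pino and Toussaint \cite{FPT} then solved it, by wrinkling, for every invariant relation that is open, or more generally microflexible and locally integrable.

Much less is known when solutions satisfy unique continuation, since microflexibility then fails. The basic example is that of complex structures. Here the work of Gromov, Landweber \cite{La} and Adachi \cite{Ad} in the 1970s settled the dimensions up to six. Dimension eight was treated recently by Samuelsen (see \cite{QT}), and Qian and Tang \cite{QT} have now shown that every almost complex structure on an open manifold is homotopic to an integrable one.

In this article we settle the corresponding question for K\"ahler--Einstein and Calabi--Yau structures. On closed manifolds these are severely restricted by Hodge theory and by Chern number inequalities. We show that on open manifolds only the equation for the first Chern class survives.

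Throughout, an \textbf{open} manifold is connected, non-compact and without boundary, and $M$ has dimension $2n\geq 4$. The metrics that we construct are in general incomplete.

\subsection{K\"ahler--Einstein and Calabi--Yau structures}

We say that a class in $H^2(M;\R)$ has \textbf{finite rank} if it is a finite real linear combination of integral classes. This is automatic if $M$ has \textbf{finite type}, by which we mean that it is the interior of a compact manifold with boundary.

\begin{theorem}\label{thm:KE}
Let $(M,J)$ be an open almost complex manifold. Let $\lambda\in\R$ and let $\kappa\in H^2(M;\R)$ have finite rank. The following are equivalent:
\begin{itemize}
\item $J$ is homotopic to a complex structure that admits a K\"ahler form $\omega$ with $\Ric(\omega)=\lambda\omega$ and $[\omega]=\kappa$.
\item $2\pi c_1(M,J)=\lambda\kappa$ in $H^2(M;\R)$.
\end{itemize}
\end{theorem}

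An \textbf{$SU(n)$-structure} is a triple $(J,\omega,\Omega)$, where $J$ is an almost complex structure, $\omega$ is a positive $(1,1)$-form, and $\Omega$ is an $(n,0)$-form such that
\[ \omega^n=\vol_\Omega:=n!\,2^{-n}\,i^{n^2}\,\Omega\wedge\bar\Omega. \]
It is \textbf{Calabi--Yau} if $\omega$ and $\Omega$ are closed. In that case $J$ is integrable and the metric is Ricci-flat, with holonomy contained in $SU(n)$.

\begin{theorem}\label{thm:CY}
Let $M$ be an open manifold and let $\kappa\in H^2(M;\R)$ have finite rank. Every $SU(n)$-structure on $M$ is homotopic to a Calabi--Yau structure with $[\omega]=\kappa$ and $[\Omega]=0$.
\end{theorem}

In general these structures cannot be obtained by pulling back those given by Yau's theorem \cite{Yau}:

\begin{example}
The octonionic $SU(3)$-structure on $S^6$ gives an $SU(4)$-structure on $S^6\times\C$ with $c_3\neq0$. By Theorem~\ref{thm:CY} it is homotopic to a Calabi--Yau structure. The resulting manifold does not immerse holomorphically in any compact K\"ahler fourfold, because there $c_3$ is divisible by the K\"ahler class (by hard Lefschetz) and hence vanishes on spheres. Nor does it immerse in a Stein fourfold, where $H^6=0$.
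\end{example}

There is also a consequence for closed manifolds. An $SU(n-1)$-structure on a $(2n-1)$-manifold $N$ is given by a $1$-form $\alpha$ and by forms $\omega$, $\Psi$ that define an $SU(n-1)$-structure on $\ker\alpha$. Following Conti and Salamon \cite{CS}, who introduced the case $n=3$, we call it \textbf{hypo} if $\omega$ and $\alpha\wedge\Psi$ are closed. We apply Theorem~\ref{thm:CY} to $N\times\R$ and restrict to $N\times\{0\}$ to obtain:

\begin{corollary}
Every $SU(n-1)$-structure on a closed $(2n-1)$-manifold is homotopic to a hypo structure.
\end{corollary}

\subsection{Periods}

The class $[\Omega]$ is constrained. For reasons of type, its products with $[\omega]$ and with all Chern classes vanish. Since they vanish already as forms, there are further constraints of higher order. This is an instance of Bott's vanishing phenomenon \cite{Bo}; for real volume-preserving foliations it was exploited by Hurder \cite{Hu}. Our next result collects these constraints in a single condition, and says that there are no others.

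\begin{theorem}\label{thm:periods}
Let $M$ be an open manifold of finite type with an $SU(n)$-structure. Let $L$ be a complex line bundle and let $\kappa=t\,c_1(L)$, with $t\in\R\setminus\{0\}$. Write $\pi:P\to M$ for the principal $SU(n)\times U(1)$-bundle of frames of $TM$ and $L$. For $\rho\in H^n(M;\C)$ the following are equivalent:
\begin{itemize}
\item The $SU(n)$-structure is homotopic to a Calabi--Yau structure with $[\omega]=\kappa$ and $[\Omega]=\rho$.
\item $\rho$ is in the image of the fiber integration $\pi_!:H^{n+n^2}(P;\C)\to H^n(M;\C)$.
\end{itemize}
If $n\leq4$, both are equivalent to $\kappa\cup\rho=0$.
\end{theorem}

\subsection{Holomorphic Haefliger structures}

The proofs have a topological part and an analytic part. The topological part rests on the following statement, whose terms are defined in Section~\ref{sec:groupoids}.

\begin{theorem}\label{thm:lifting}
Let $q\geq1$ and let $X$ be a CW complex of dimension at most $2q+1$. Let $\nu$ be a complex vector bundle of rank $q$ over $X$ and let $L_1,\dots,L_r$ be complex line bundles. Then there exists a holomorphic Haefliger structure on $X$ with normal bundle $\nu$ for which all the $L_a$ are transversely holomorphic.
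\end{theorem}

We use it with $q=n-1$. The last transverse direction is supplied by the canonical bundle, whose total space carries a holomorphic volume form. Since an open $2n$-manifold may have homotopy dimension $2n-1=2q+1$, we need the whole range of the theorem.

\begin{remark}
For $r=0$ and $\dim X\leq 2q-1$, Theorem~\ref{thm:lifting} is \cite[Theorem B]{QT}. Our proof follows the strategy of Qian and Tang. The use of a single stable obstruction, its comparison with roots of unity (which builds on Milnor \cite{Mi}), and the toric foliation are theirs. Their detection argument stops one Chern degree short of what we need \cite[Lemma 4.2]{QT}, and we replace it by Lemmas~\ref{lem:onto} and~\ref{lem:detect}. We give the whole proof, since we must also carry the line bundles along.
\end{remark}

The analytic part is Proposition~\ref{prop:MA}. It says that the complex Monge--Amp\`ere equation can be solved near any subcomplex of positive codimension in an open K\"ahler manifold. For $\lambda\neq0$, Theorem~\ref{thm:KE} needs only this, holonomic approximation, and \cite{QT}.

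\begin{remark}
All our statements concern existence. We do not prove a parametric h-principle, nor do we improve on Adachi's connectivity bound for the holomorphic classifying space. For K\"ahler classes that are not multiples of a rational class, our construction yields only a sufficient condition on the periods (Proposition~\ref{prop:periods}). The method does not cover holonomy $Sp(k)$ with $k\geq2$.
\end{remark}

\subsection{Structure of the paper}

Section~\ref{sec:groupoids} recalls the groupoids and the h-principles that we use, and Section~\ref{sec:stable} the obstruction theory. Theorem~\ref{thm:lifting} is proven in Section~\ref{sec:lifting}. In Section~\ref{sec:volume} we construct holomorphic volume forms and prescribe their periods. Section~\ref{sec:MA} deals with the Monge--Amp\`ere equation. These ingredients are combined in Section~\ref{sec:proofs}.

\section{Preliminaries: groupoids and open manifolds}\label{sec:groupoids}

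\subsection{Holomorphic groupoids}

We write $T^r$ for the compact $r$-torus. Let $\Gamma_{q,r}$ be the \'etale groupoid over $\C^q$ whose arrows are germs of tuples $(g,\gamma_1,\dots,\gamma_r)$. Here $g$ is a local biholomorphism and the $\gamma_a$ are nowhere vanishing holomorphic functions. They compose as the maps
\[ (z,v_1,\dots,v_r)\mapsto\big(g(z),\gamma_1(z)v_1,\dots,\gamma_r(z)v_r\big). \]
We also use the subgroupoids $S\Gamma_{q,r}\subset U\Gamma_{q,r}\subset\Gamma_{q,r}$, defined respectively by $\det g'=1$ and $|\det g'|=1$.

Let $\Gamma$ be one of these groupoids. A \textbf{$\Gamma$-structure} on a space is an equivalence class of $\Gamma$-cocycles. Concordance classes of $\Gamma$-structures on a CW complex correspond to homotopy classes of maps into $B\Gamma$ \cite{Ha}. The derivatives $g'$ define the \textbf{normal bundle} $\nu$, and the $\gamma_a$ define line bundles $L_a$. We describe a $\Gamma_{q,r}$-structure as a \textbf{holomorphic Haefliger structure} with $r$ \textbf{transversely holomorphic} line bundles. The bundles are classified by a map
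\[ B\Gamma_{q,r}\longrightarrow B_q:=BU(q)\times BT^r, \]
whose homotopy fiber we denote by $F_{q,r}$.

\begin{theorem}[Landweber \cite{La}, Adachi \cite{Ad}]\label{thm:Adachi}
The space $F_{q,0}$ is $q$-connected.
\end{theorem}

The closed form $dz_1\wedge\dots\wedge dz_n$ is invariant under $S\Gamma_{n,r}$. It therefore defines a class in $H^n(B S\Gamma_{n,r};\C)$, which we call the \textbf{period class}. A complex $n$-manifold with a holomorphic volume form $\Omega$ and $r$ holomorphic line bundles carries an $S\Gamma_{n,r}$-structure, and its period class is $[\Omega]$.

\subsection{Open manifolds}

Let $M$ be an open manifold. It has the homotopy type of a CW complex of dimension less than $\dim M$. It also has a \textbf{spine}: a subcomplex $A$ of positive codimension in a smooth triangulation, such that the identity of $M$ is isotopic to an embedding into any given neighborhood of $A$ \cite{Gr,EM}.

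The next statement follows from the Gromov--Phillips transversality theorem.

\begin{theorem}[Haefliger \cite{Ha}]\label{thm:Haefliger}
Let $M$ be an open $2n$-manifold and let $\Gamma$ be one of the above groupoids over $\C^n$. Consider a $\Gamma$-structure on $M$ and a real isomorphism $\Phi:TM\to\nu$. This pair is concordant to one in which the local maps to $\C^n$ are local diffeomorphisms and $\Phi$ is their differential.
\end{theorem}

In particular $M$ acquires a complex structure, homotopic to the one induced by $\Phi$, for which the $L_a$ are holomorphic. If $\Gamma=S\Gamma_{n,r}$, it also acquires a holomorphic volume form, and the homotopy is one of pairs $(J,\Omega)$.

\begin{theorem}[Holonomic approximation \cite{EM}]\label{thm:holonomic}
Let $A\subset M$ be a subcomplex of positive codimension. Let $\mathcal R\subset J^2(M,\R)$ be an open subset that admits a section. Then there is a diffeotopy $h_t$ of $M$, and a function defined near $h_1(A)$ whose $2$-jet takes values in $\mathcal R$.
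\end{theorem}

\subsection{The affine quadric}\label{ssec:quadric}

For $j\geq1$, the quadric $Q^j=\{\sum z_k^2=1\}\subset\C^{j+1}$ retracts onto the totally real sphere $S^j$. Its tangent bundle is stably trivial and lies in the stable range, so it is trivial, also as an $SL_j(\C)$-bundle. Its standard holomorphic volume form has non-zero integral over $S^j$.

\section{Preliminaries: obstruction theory in the stable range}\label{sec:stable}

The lemmas in this section are versions of \cite[Proposition 2.1, Lemmas 3.1 and 4.1]{QT}.

\subsection{Twisted cohomology}

By a \textbf{local system} on a space $B$ we mean a parametrized spectrum \cite{MS}. Given a local system $\cM$ and maps $Y\to X\to B$, we write $\Sec(X,Y;\cM)$ for the spectrum of sections over $X$ that are trivialized over $Y$, and
\[ \HH^a(X,Y;\cM)=\pi_{-a}\Sec(X,Y;\cM). \]
Suppose that $\cM$ has finitely many non-zero homotopy groups, or that $(X,Y)$ is finite-dimensional. The Atiyah--Hirzebruch spectral sequence then shows that
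\begin{equation}\label{eq:vanishing}
H^{t+a}(X,Y;\pi_t\cM)=0\ \text{ for all }t\quad\Longrightarrow\quad\HH^a(X,Y;\cM)=0.
\end{equation}
If $\cM$ is rational, then $\HH^*(X;\cM)$ is a module over $H^*(X;\Q)$. The Gysin sequence and the Leray--Hirsch theorem then hold as usual for bundles over $X$.

\subsection{The obstruction class}

For the rest of this section we fix $q\geq1$ and a map $p:E\to B$ with $q$-connected homotopy fibers $E_b$. We assume that $B$ is simply connected, with finitely many cells in each dimension. A \textbf{lift} of a map into $B$ consists of a map into $E$ and a homotopy over $B$. The following class is a truncation of the stable Euler class of Klein and Williams \cite{KW}.

\begin{lemma}\label{lem:obstruction}
There is a local system $\cA$ on $B$, with homotopy groups in degrees $q+1\leq t\leq 2q-1$, such that:
\begin{itemize}
\item Given $Y\to X\to B$, each homotopy class of lifts $s$ over $Y$ defines a class $\delta(s)\in\HH^1(X,Y;\cA)$, which is natural for maps of pairs.
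\item If $Y$ is empty, $\dim X\leq2q$, and this class vanishes, then $X\to B$ lifts.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\cA_b$ be the fiber of the augmentation $\Sigma^\infty_+E_b\to\mathbb S$, with its homotopy groups above degree $2q-1$ killed. The connecting map is a section $\delta$ of $\Sigma\cA$. A point of $E_b$ splits the augmentation and thus gives a path from $\delta_b$ to zero. This defines $\delta(s)$.

After choosing a base point, the map from $E_b$ to the space of such paths becomes $E_b\to\Omega^\infty\tau_{\leq2q-1}\Sigma^\infty E_b$. It is $2q$-connected by Freudenthal's theorem. Hence a nullhomotopy of $\delta$ over a complex of dimension at most $2q$ comes from a lift.
\end{proof}

\subsection{Roots of unity}

Consider the fiberwise function spectrum $\cL=\Hom(\mathbb S_\Q,\cA)$. It is rational and its homotopy groups lie in degrees $q\leq t\leq2q-1$. In particular $\pi_t\cL=0$ for $t\leq0$.

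Let $K$ be the semidirect product of a torus and a finite group. We write $K^\tau$ for the discrete group obtained by replacing the torus by its torsion subgroup.

\begin{lemma}\label{lem:rational}
For every map $BK\to B$ there is a natural isomorphism
\[ \HH^1(BK,BK^\tau;\cA)\cong\HH^1(BK;\cL). \]
\end{lemma}
\begin{proof}
The homotopy fiber of $BK^\tau\to BK$ is an Eilenberg--MacLane space of type $(\Q^{\dim K},1)$, which is acyclic modulo every prime. Therefore $H_*(BK,BK^\tau;\Z)$ is a rational vector space, and so is the relative cohomology with any constant coefficients. It follows that $\Sec(BK,BK^\tau;\cA)$ is a rational spectrum. It is then unchanged by $\Hom(\mathbb S_\Q,-)$, so it agrees with $\Sec(BK,BK^\tau;\cL)$.

The group $K^\tau$ is a union of finite groups, so $BK^\tau$ is rationally acyclic. Hence $\HH^a(BK^\tau;\cL)=\pi_{-a}\cL=0$ for $a=0,1$, and the sequence of the pair gives the claim.
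\end{proof}

\begin{lemma}\label{lem:free}
Let $f:X\to B$ be a map, where $X$ has finitely many cells in each dimension. Let $u_1=1,u_2,\dots,u_k\in H^*(X;\Q)$ be homogeneous classes such that
\[ \bigoplus_jH^{d-|u_j|}(B;\Q)\to H^d(X;\Q),\qquad(z_j)\mapsto\sum_ju_j\,f^*z_j, \]
is bijective for $d\leq2q$. Then $f^*$ is injective on $\HH^1(B;\cL)$.
\end{lemma}
\begin{proof}
For every rational local system $\cM$, the same formula defines a natural map $\bigoplus_j\Sigma^{-|u_j|}\Sec(B;\cM)\to\Sec(X;\cM)$. If $\cM$ has a single homotopy group, in a degree $t\leq2q-1$, the hypothesis for $d=t,t+1$ shows that $\pi_{-1}$ of the fiber of this map vanishes. By induction on the Postnikov tower, the same holds for $\cM=\cL$. The map is therefore injective on $\pi_{-1}$, and $f^*$ is its restriction to the first summand.
\end{proof}

\section{Existence of holomorphic Haefliger structures}\label{sec:lifting}

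\subsection{Connectivity}

We first observe that the line bundles do not affect Theorem~\ref{thm:Adachi}.

\begin{lemma}\label{lem:connected}
The space $F_{q,r}$ is $q$-connected.
\end{lemma}
\begin{proof}
It is connected, because $B\Gamma_{q,r}$ is connected and $B_q$ is simply connected. Let $1\leq j\leq q$. A map $S^j\to F_{q,r}$ is a $\Gamma_{q,r}$-structure on $S^j$ together with continuous trivializations of $\nu$ and of the $L_a$. We pull these back to $V=Q^j\times\C^{q-j}$, whose tangent bundle is trivial. By Theorem~\ref{thm:Haefliger}, we can assume that the structure is induced by holomorphic line bundles over a complex structure $J$ on $V$ that is homotopic to the standard one.

The sphere $S^j\subset V$ is then formally totally real for $J$. By the h-principle for totally real immersions \cite{Gr,EM}, it is homotopic to a totally real immersion. We pull everything back to a thin tubular neighborhood $W$ of this immersion, which we can take to be Stein. Since $H^1(W;\mathcal O)=0$, the trivializations of the $L_a$ are homotopic to holomorphic ones. Our map is thus homotopic to one that factors through $F_{q,0}$, and Theorem~\ref{thm:Adachi} applies.
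\end{proof}

For the rest of this section we set
\[ m=2q+r,\qquad B=B_m,\qquad E=B\Gamma_{q,r}. \]
We let $p:E\to B$ classify $\nu\oplus\C^{m-q}$ and the line bundles. Since $U(m)/U(q)$ is $2q$-connected, the fibers of $p$ are $q$-connected and Section~\ref{sec:stable} applies. When the coefficients of $\HH^*$ are omitted, they are $\cL$.

\subsection{Detection on coordinate tori}

Let $T=T^m\times T^r$ be the maximal torus of $U(m)\times T^r$. For $I\subset\{1,\dots,m\}$ we write $T_I=T^I\times T^r\subset T$. The class $x_i\in H^2(BT_I;\Q)$ is the Chern class of the $i$th coordinate character.

\begin{lemma}\label{lem:onto}
Let $|I|\geq q-1$ and $a\leq0$. Then $\HH^a(BT)\to\HH^a(BT_I)$ is surjective.
\end{lemma}
\begin{proof}
Let $k=|I|$. The map $BT_I\to B$ factors through the flag bundle $BT_I\to B_k$. By Leray--Hirsch, $\HH^a(BT_I)$ is spanned by products of polynomials in the $x_i$ with classes of degree at most $a$ on $B_k$. The polynomials extend to $BT$. Hence it is enough to show that $\HH^a(B)\to\HH^a(B_k)$ is surjective for all $a\leq0$, or equivalently that $\HH^{a+1}(B,B_k)\to\HH^{a+1}(B)$ is injective.

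The cohomology $H^*(B,B_k;\Q)$ is the ideal $(c_{k+1},\dots,c_m)$, which vanishes below degree $2k+2$. By \eqref{eq:vanishing} we have $\HH^{a+1}(B,B_k)=0$, unless $a=0$ and $k=q-1$.

In the remaining case we use Bott periodicity to choose a map $(S^{2q},*)\to(B,B_{q-1})$ on which $c_q\neq0$. It is an isomorphism on rational cohomology up to degree $2q$. Applying \eqref{eq:vanishing} to its mapping cone, we see that the first arrow in
\[ \HH^1(B,B_{q-1})\to\HH^1(S^{2q},*)\to\HH^1(S^{2q}) \]
is injective. The second arrow is injective because $\HH^0(*)=\pi_0\cL=0$. The composition factors through $\HH^1(B)$, which proves the claim.
\end{proof}

\begin{lemma}\label{lem:detect}
A class in $\HH^1(BT)$ that vanishes on every $BT_I$ with $|I|=q$ is zero.
\end{lemma}
\begin{proof}
For $i\in I$, the map $BT_{I\setminus i}\to BT_I$ is a circle bundle with Euler class $x_i$. Its Gysin sequence reads
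\[ \HH^{a-1}(BT_I)\to\HH^{a-1}(BT_{I\setminus i})\to\HH^{a-2}(BT_I)\xrightarrow{x_i}\HH^a(BT_I)\to\HH^a(BT_{I\setminus i}). \]
If $|I|\geq q$ and $a\leq1$, the first arrow is surjective by Lemma~\ref{lem:onto}. Multiplication by $x_i$ is then injective.

We now show, by induction on $|I|\geq q$, that the restriction $v$ of the given class to $BT_I$ vanishes. Let $|I|\geq q+1$, and relabel so that $I$ contains $1,\dots,q+1$. Suppose that we have written $v=x_1\cdots x_s\,w$ for some $0\leq s\leq q$. On $BT_{I\setminus\{s+1\}}$ the class $v$ vanishes, and the factors $x_1,\dots,x_s$ can be cancelled there. So $w$ vanishes there too, and is therefore divisible by $x_{s+1}$. We end up with $v=x_1\cdots x_{q+1}\,w$, where $w\in\HH^{-2q-1}(BT_I)$. This group is zero by \eqref{eq:vanishing}.
\end{proof}

\subsection{A toric foliation}\label{ssec:toric}

Let $H=T^q\times T^r$, with coordinate characters $\xi_1,\dots,\xi_q,y_1,\dots,y_r$. We choose characters $w_1,\dots,w_m$ of $H$ such that:
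\begin{itemize}
\item $(w_1,\dots,w_m)\equiv(\xi_1,\dots,\xi_q,0,\dots,0)$ modulo $2$, and
\item any $q+r$ of them are linearly independent.
\end{itemize}
This is possible because a congruence class of integer matrices is Zariski dense. The characters $(w,y)$ define a homomorphism $H\to T$, and hence a map $BH\to B$.

\begin{lemma}\label{lem:H}
The map $\HH^1(B)\to\HH^1(BH)$ is injective.
\end{lemma}
\begin{proof}
The monomials $\xi_1^{a_1}\cdots\xi_q^{a_q}$ with $a_i\leq q-i$ are a basis of $\Z[\xi]$ over the symmetric polynomials. We take them as the classes $u_j$ in Lemma~\ref{lem:free}. Modulo $2$, the Chern classes of $BU(m)$ pull back to the elementary symmetric polynomials in $\xi_1,\dots,\xi_q$. So in each degree $d\leq2q$, the map in that lemma is given by an integer matrix that is invertible modulo $2$. It is then invertible over $\Q$.
\end{proof}

Let $U\subset\C^m$ be the set of points with at most $q$ vanishing coordinates. Its complement is a finite union of subspaces of real codimension $2q+2$, so $U$ is $2q$-connected. The torus $T$ acts diagonally on $U\times\C^r$. Each point of $U$ has at least $q+r$ non-zero coordinates, so the complexification $H_\C$ acts locally freely on $U$. Its orbits form a holomorphic foliation of codimension $q$. The locally $H_\C$-invariant holomorphic sections of the $r$ coordinate line bundles turn it into a $\Gamma_{q,r}$-structure, which is preserved by $T$.

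Let $G\subset T$ be the subgroup generated by $T^\tau$ and the image of $H$. We make it into a Lie group whose identity component is the image of $H$. This component moves points along the leaves and preserves the invariant sections. Hence the transition functions of the bundle
\[ U_{hG}=EG\times_GU\longrightarrow BG \]
act on transverse charts by locally constant germs, and $U_{hG}$ inherits a $\Gamma_{q,r}$-structure. The orthogonal splitting $U\times\C^m=TU\cong\nu\oplus\operatorname{Lie}(H_\C)$ is equivariant, with trivial action on the last summand. We have thus constructed a lift $s_U$ of the map $U_{hG}\to BT\to B$.

\subsection{Proof of Theorem \ref{thm:lifting}}

\begin{proof}
We compare $s_U$ with the lift given by linear germs.

\pfstep{The linear lift}
Let $N=(T^q\rtimes\mathfrak S_q)\times T^r\subset U(q)\times T^r$. The linear action of $N^\tau$ on $\C^q\times\C^r$ defines a homomorphism into the isotropy of $\Gamma_{q,r}$ at the origin. It gives a lift $s_{\mathrm{lin}}$ of $BN^\tau\to B$. Using Lemma~\ref{lem:rational}, we regard $\delta(s_{\mathrm{lin}})$ as a class in $\HH^1(BN)$. Since $H^*(B,BN;\Q)$ vanishes below degree $2q+2$, we have $\HH^2(B,BN)=0$. So $\delta(s_{\mathrm{lin}})$ is the pullback of a class
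\[ o\in\HH^1(B). \]
We will show that $o=0$.

\pfstep{The toric lift}
The map $U_{hG}\to BG$ is $(2q+1)$-connected. By \eqref{eq:vanishing}, the class $\delta(s_U)$ therefore comes from a unique class in $\HH^1(BT,BG;\cA)$. Let
\[ \eta\in\HH^1(BT,BT^\tau;\cA)\cong\HH^1(BT) \]
be its pullback. The map of pairs $(BH,BH^\tau)\to(BT,BG)$ factors through $(BH,BH)$. Hence $\eta$ vanishes on $BH$.

\pfstep{Comparing the two}
Let $|I|=q$, and let $z_I\in U$ have coordinates $0$ in $I$ and $1$ elsewhere. This point is fixed by $T_I^\tau$, so it defines a map $BT_I^\tau\to U_{hG}$ over $BG$. The slice $z_I+\C^I$ is transverse to the foliation at $z_I$, and $T^\tau_I$ acts linearly on the slice and on the line bundles over it. Moreover, the splitting at $z_I$ is the identity of $\C^I$ plus an isomorphism $\operatorname{Lie}(H_\C)\cong\C^{I^c}$ between trivial representations. Any two such isomorphisms are homotopic.

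It follows that, after permuting coordinates, $s_U$ and $s_{\mathrm{lin}}$ restrict to homotopic lifts over $BT_I^\tau$. So $\eta$ and $o$ agree on $BT_I$. By Lemma~\ref{lem:detect} they agree on $BT$. Then $o$ vanishes on $BH$, and Lemma~\ref{lem:H} gives $o=0$.

\pfstep{Conclusion}
We have shown that $\delta(s_{\mathrm{lin}})=0$. In particular the absolute class $\delta\in\HH^1(BN;\cA)$ vanishes. The fiber of $BN\to B_q$ is a closed manifold of Euler characteristic one. The Becker--Gottlieb transfer \cite{BG}, in its fiberwise form \cite[Chapter 15]{MS}, then shows that pullback along this map is injective for every local system. Hence $\delta$ vanishes on $B_q$.

By Lemma~\ref{lem:obstruction}, the $2q$-skeleton of $B_q$ carries a $\Gamma_{q,r}$-structure whose line bundles are the universal ones and whose normal bundle is stably the universal one. Over a complex of dimension $2q$, stably isomorphic complex bundles of rank $q$ are isomorphic. Finally, $B_q$ has cells in even dimensions only, so every map $X\to B_q$ with $\dim X\leq2q+1$ deforms into this skeleton.
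\end{proof}

\section{Holomorphic volume forms}\label{sec:volume}

In this section $q=n-1$, and $M$ is an open $2n$-manifold with complex line bundles $L_1,\dots,L_r$.

\subsection{The canonical bundle}

Given a germ $g$ of biholomorphism at $z\in\C^q$ and a constant $c\in U(1)$, we consider the germ at $(z,0)\in\C^n$ of
\begin{equation}\label{eq:canonical}
(z,w)\longmapsto\Big(g(z),\ \frac{c\,w}{\det g'(z)}\Big).
\end{equation}
Its Jacobian is $c$. Keeping the functions $\gamma_a$ unchanged, and giving $U(1)$ the discrete topology, we obtain a morphism $\Gamma_{q,r}\times U(1)\to U\Gamma_{n,r}$. For $c=1$ it induces a map
\[ \iota:B\Gamma_{q,r}\to BS\Gamma_{n,r}. \]
The standard volume form restricts to zero on $\C^q\times\{0\}$, so $\iota$ pulls back the period class to zero.

\begin{proposition}\label{prop:volume}
The following hold, and in both cases the $L_a$ can be made holomorphic for the resulting complex structure.
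\begin{enumerate}
\item An almost complex structure on $M$ with $c_1=0$ in $H^2(M;\R)$ is homotopic to a complex structure whose canonical bundle has a flat Hermitian metric.
\item The pair $(J,\Omega)$ of an $SU(n)$-structure on $M$ is homotopic to a complex structure with an exact holomorphic volume form.
\end{enumerate}
\end{proposition}
\begin{proof}
The homotopy dimension of $M$ is at most $2n-1=2q+1$. Hence $TM$ has a nowhere vanishing section, and $TM=\nu\oplus\C$. By Theorem~\ref{thm:lifting} there is a $\Gamma_{q,r}$-structure with bundles $\nu$ and $L_a$.

In case (1), the Bockstein sequence shows that $\det TM$ is defined by a locally constant $U(1)$-cocycle. We use it for the constants $c$ in \eqref{eq:canonical}. The resulting $U\Gamma_{n,r}$-structure has normal bundle
\[ \nu\oplus\big((\det\nu)^{-1}\otimes\det TM\big)\cong TM, \]
and we apply Theorem~\ref{thm:Haefliger}.

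In case (2), $\nu$ is an $SU(q)$-bundle, so $\nu\oplus(\det\nu)^{-1}\cong TM$ as $SL_n(\C)$-bundles. We apply $\iota$ and then Theorem~\ref{thm:Haefliger}. The volume form is exact because the period class is invariant under concordance.
\end{proof}

\subsection{Prescribing the periods}

We create periods by attaching copies of the quadric to the classifying space.

\begin{proposition}\label{prop:periods}
Suppose that $M$ has finite type and carries an $SU(n)$-structure. Let $\pi:P\to M$ be the principal $SU(n)\times T^r$-bundle of frames of $TM$ and of the $L_a$. Let $\rho\in H^n(M;\C)$ lie in the image of $\pi_!$. Then $(J,\Omega)$ is homotopic to a complex structure with a holomorphic volume form in the class $\rho$, for which the $L_a$ are holomorphic.
\end{proposition}
\begin{proof}
Let $X\simeq M$ be a finite complex of dimension at most $2n-1$. We write $\rho=\sum_{b=1}^ks_b\rho_b$, where $s_b\in\C\setminus\{0\}$ and each $\rho_b$ lies in the image of $\pi_!$ with rational coefficients. Let $u:X\to E=B\Gamma_{q,r}$ classify the structure used in the proof of Proposition~\ref{prop:volume}(2).

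\pfstep{Fiberwise homology}
For a fibration $Z\to X$, consider the local system $x\mapsto\Sigma^\infty_+Z_x$ and put
\[ \mathcal H(Z)=\HH^n(X;\Sigma^\infty_+Z_x)\otimes\Q. \]
The augmentation maps $\mathcal H(Z)$ to $H^n(X;\Q)$. We denote its image by $\mathcal I(Z)$. Since $X$ is finite, rationalization commutes with taking sections. Poincar\'e duality in the fibers thus identifies $\mathcal I(P)$ with the image of $\pi_!$.

A map $Z'\to Z$ over $X$ gives $\mathcal I(Z')\subset\mathcal I(Z)$. Moreover,
\begin{equation}\label{eq:image}
\mathcal I(Z')=\mathcal I(Z)\quad\text{if the map is $(n-1)$-connected on fibers.}
\end{equation}
Indeed, the cofiber of the map of local systems then has homotopy groups in degrees $t\geq n$. Its $\HH^n$ vanishes by \eqref{eq:vanishing}, because $\dim X<2n$. So $\mathcal H(Z')\to\mathcal H(Z)$ is surjective.

\pfstep{Passing to the path fibration}
Let $P'\subset P$ be the reduction to $SU(q)\times T^r$ given by $TM=\nu\oplus\C$. Let $P''\supset P'$ be its extension to $U(q)\times T^r$. Let $\cP_x$ be the space of paths in $E$ from $u(x)$ to a base point. Projecting paths to $B_q$ gives a map $\cP\to P''$ over $X$. Its homotopy fibers are loop spaces of $F_{q,r}$, so it is $q$-connected by Lemma~\ref{lem:connected}. The inclusion $P'\subset P$ is $(2n-2)$-connected. By \eqref{eq:image},
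\[ \rho_b\in\mathcal I(P)=\mathcal I(P')\subset\mathcal I(P'')=\mathcal I(\cP). \]

\pfstep{Attaching spheres}
Let $Y$ be a wedge of $k$ copies of $S^n$. By the previous step, for some integer $d\geq1$ all the classes $d\rho_b$ come from $\HH^n(X;\Sigma^\infty_+\cP_x)$. Together they define a section of the bundle with fiber $\Omega^\infty\Sigma^\infty(Y\wedge(\cP_x)_+)$. The space $Y\wedge(\cP_x)_+$ is $(n-1)$-connected, so its stabilization map is $(2n-1)$-connected. The section therefore comes from a section of the bundle with fiber $Y\wedge(\cP_x)_+$.

The homotopy fiber over $u(x)$ of the collapse $E\vee Y\to E$ is obtained from $Y\times\cP_x$ by coning off $\{*\}\times\cP_x$. It is thus naturally equivalent to $Y\wedge(\cP_x)_+$. Our section is then a lift
\[ \tilde u:X\to E\vee Y \]
of $u$, which pulls back the generator of the $b$th sphere to $d\rho_b$.

\pfstep{Conclusion}
We extend $\iota$ to a map $E\vee Y\to BS\Gamma_{n,r}$. On the $b$th sphere we use the quadric $Q^n$, with trivial line bundles and with its volume form scaled to have period $s_b/d$. All the bundles of this structure are trivial (Section~\ref{ssec:quadric}). So the composition to $BSU(n)\times BT^r$ factors, up to homotopy, through the collapse onto $E$.

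Composing with $\tilde u$, we obtain an $S\Gamma_{n,r}$-structure on $M$ whose bundles are isomorphic to those of $\iota\circ u$. These are the $SL_n(\C)$-bundle $TM$ and the $L_a$. Its period class is $\sum_b(s_b/d)\,d\rho_b=\rho$. We conclude with Theorem~\ref{thm:Haefliger}.
\end{proof}

\section{The Monge--Amp\`ere equation near a spine}\label{sec:MA}

Let $V$ be a complex $n$-manifold without compact components. We fix a closed real $(1,1)$-form $\theta$, a positive volume form $\mu$, and $\lambda\in\R$. A real function $\phi$ is \textbf{admissible} if $\omega_\phi=\theta+\ddb\phi$ is positive. In that case we set
\[ f(\phi)=\log\frac{\omega_\phi^n}{\mu}+\lambda\phi. \]
A \textbf{wall} is a compact set $C\subset V$ on which some smooth real function $\ell$, defined near $C$ and with $d\ell\neq0$, vanishes. A subcomplex of positive codimension is a countable union of walls.

\begin{proposition}\label{prop:MA}
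Let $A\subset V$ be a countable union of walls. If $V$ has a smooth admissible function, then some neighborhood of $A$ has a smooth admissible function $\phi$ with $f(\phi)=0$.
\end{proposition}

We treat one wall at a time. We first solve the equation on the wall, and then on a neighborhood of it.

\subsection{Solving on a wall}

The first step changes only the second normal derivative along the wall. It is in the spirit of the local flexibility lemma of Gromov \cite{Gr} and B\"ar--Hanke \cite{BH}.

\begin{lemma}\label{lem:wall}
Let $\phi$ be smooth and admissible, with $f(\phi)=0$ on an open set $O$. Let $C$ be a wall. Then there is a smooth function $v$, vanishing on $O$, such that $\phi+v$ is admissible and $f(\phi+v)=0$ on $C$.
\end{lemma}
\begin{proof}
The form $\beta=i\partial\ell\wedge\bar\partial\ell$ is semipositive of rank one. Let $\tau>0$ be its trace with respect to $\omega_\phi$. For any function $a$ we have $(\omega_\phi+a\beta)^n=(1+a\tau)\omega_\phi^n$, and $\omega_\phi+a\beta$ is positive exactly where $1+a\tau>0$. We take
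\[ a=\psi\,\frac{e^{-f(\phi)}-1}{\tau}, \]
where $0\leq\psi\leq1$ equals $1$ on $C$ and has compact support in the domain of $\ell$. The forms $\omega_\phi+sa\beta$, with $s\in[0,1]$, are then uniformly positive on the support of $a$.

Let $\zeta:\R\to\R$ be smooth, with $\zeta(0)=\zeta'(0)=0$ and $\zeta''(0)=1$. We require that $0\leq\zeta''\leq1$ and that $\zeta''$ is supported in $[-\varepsilon,\varepsilon]$. Then $\zeta$ and $\zeta'$ are $O(\varepsilon)$ on bounded sets. The function $v=a\,\zeta(\ell)$ therefore satisfies
\[ \ddb v=\zeta''(\ell)\,a\beta+O(\varepsilon), \]
so $\phi+v$ is admissible for small $\varepsilon$. On $C$ we have $v=0$ and $\ddb v=a\beta$, which gives $f(\phi+v)=0$. On $O$ we have $a=0$.
\end{proof}

\subsection{Solving near a wall}

We fix a H\"older exponent $0<\alpha<1$.

\begin{lemma}\label{lem:near}
Let $K$ and $C$ be compact. Let $\phi$ be smooth and admissible, with $f(\phi)=0$ on $C$ and on a neighborhood of $K$. Then there are smooth functions $u$, supported in a fixed compact set and arbitrarily small in $C^{2,\alpha}$, such that $f(\phi+u)=0$ on a neighborhood of $K\cup C$.
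\end{lemma}
\begin{proof}
Choose a compact domain $D\subset V$ with smooth boundary that contains $K\cup C$ in its interior. Each component of $D$ has non-empty boundary. The map $u\mapsto f(\phi+u)$ is continuously differentiable from a neighborhood of $0$ in $C^{2,\alpha}(D)$ to $C^\alpha(D)$. Its derivative at $0$ is $\Delta+\lambda$, where $\Delta$ is a positive multiple of the Laplacian of the K\"ahler metric $\omega_\phi$.

We claim that this derivative is surjective; note that no boundary condition is imposed. Its range contains that of the Dirichlet problem, which consists of the functions orthogonal to the finite-dimensional Dirichlet kernel. If the range were a proper subspace, a non-zero element of that kernel would be orthogonal to all of it. By Green's formula, its normal derivative would also vanish on $\partial D$. This contradicts unique continuation.

By the Lyusternik--Graves theorem, our map is open at $0$. Let $\chi_\varepsilon$ be a cutoff function that equals $1$ near $C$, is supported in the $\varepsilon$-neighborhood of $C$, and has $d\chi_\varepsilon=O(1/\varepsilon)$. Since $f(\phi)$ vanishes on $C$, the function $\chi_\varepsilon f(\phi)$ is $O(\varepsilon)$ in $C^0$ and bounded in $C^1$. It is therefore $O(\varepsilon^{1-\alpha})$ in $C^\alpha$. Hence the equation
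\[ f(\phi+u)=(1-\chi_\varepsilon)f(\phi) \]
has solutions on $D$ that tend to zero in $C^{2,\alpha}$ as $\varepsilon\to0$. They are smooth in the interior of $D$ by elliptic regularity \cite{GT}. The right hand side vanishes near $K\cup C$. It remains to multiply $u$ by a fixed cutoff function that equals $1$ near $K\cup C$ and is supported in the interior of $D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:MA}]
Write $A=\bigcup_{j\geq1}C_j$. We construct smooth admissible functions $\phi_j$ on $V$ and compact sets $K_j$, such that $K_j$ is a neighborhood of $K_{j-1}\cup C_j$ and $f(\phi_j)=0$ near $K_j$. We start with $K_0=\emptyset$ and any smooth admissible $\phi_0$.

Given $\phi_{j-1}$, we apply Lemma~\ref{lem:wall} to $C_j$, and then Lemma~\ref{lem:near} to $K_{j-1}$ and $C_j$. The first correction vanishes near $K_{j-1}$ and the second is as small as we like. We can thus arrange that, on $K_{j-1}$,
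\[ \|\phi_j-\phi_{j-1}\|_{C^{2,\alpha}}\leq2^{-j}\qquad\text{and}\qquad\omega_{\phi_j}\geq(1-2^{-j})\,\omega_{\phi_{j-1}}. \]
The set $\bigcup_jK_j$ is open and contains $A$. On it, the $\phi_j$ converge locally in $C^{2,\alpha}$ to an admissible solution of $f(\phi)=0$. This solution is smooth by elliptic regularity.
\end{proof}

\subsection{Solving on an open manifold}

\begin{corollary}\label{cor:MA}
Let $M$ be an open complex manifold, with $\theta$, $\mu$ and $\lambda$ as above. Then there is an embedding $e:M\to M$, isotopic to the identity, and a smooth admissible function $\phi$ on $e(M)$ with $\omega_\phi^n=e^{-\lambda\phi}\mu$.
\end{corollary}
\begin{proof}
The complex Hessian is a surjective bundle map from $J^2(M,\R)$ to the real $(1,1)$-forms. Admissibility is therefore an open relation that has a section. Let $A$ be a spine. By Theorem~\ref{thm:holonomic}, there is an admissible function on a neighborhood $V$ of $h_1(A)$. Proposition~\ref{prop:MA} solves the equation on a smaller neighborhood of $h_1(A)$. Since $h_1(A)$ is again a spine, $M$ can be isotoped into that neighborhood.
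\end{proof}

\section{The h-principles}\label{sec:proofs}

We now prove the remaining theorems from the introduction. Pulling back by the embedding of Corollary~\ref{cor:MA} changes neither homotopy classes of structures nor cohomology classes. It is therefore enough to construct the metrics on its image. For a positive volume form $\mu$ we write $\Ric(\mu)=-\ddb\log\mu$. This form represents $2\pi c_1$, and $\Ric(\omega)=\Ric(\omega^n)$.

\begin{proof}[Proof of Theorem \ref{thm:KE}]
The condition is necessary because the Ricci form represents $2\pi c_1$.

Suppose that it holds and that $\lambda\neq0$. We can assume that $J$ is integrable, by \cite{QT}, or by Theorems~\ref{thm:lifting} and~\ref{thm:Haefliger} with $q=n$. We choose any $\mu$ and apply Corollary~\ref{cor:MA} with $\theta=\Ric(\mu)/\lambda$. Then $[\omega_\phi]=\kappa$ and
\[ \Ric(\omega_\phi)=\Ric(\mu)+\lambda\,\ddb\phi=\lambda\,\omega_\phi. \]

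Suppose now that $\lambda=0$, and write $\kappa=\sum_at_a\,c_1(L_a)$. By Proposition~\ref{prop:volume}(1), we can assume that $J$ is integrable, that the $L_a$ are holomorphic, and that there is a volume form $\mu$ with $\Ric(\mu)=0$. The corresponding combination of Chern forms of the $L_a$ is a closed real $(1,1)$-form $\theta$ in the class $\kappa$. Corollary~\ref{cor:MA} gives a K\"ahler form in this class with $\omega_\phi^n=\mu$, and it is Ricci-flat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CY}]
We argue as in the case $\lambda=0$ above, using Proposition~\ref{prop:volume}(2) and $\mu=\vol_\Omega$. The triple $(J,\omega_\phi,\Omega)$ is Calabi--Yau. It is homotopic to the given $SU(n)$-structure because the underlying pairs $(J,\Omega)$ are homotopic and $SL_n(\C)/SU(n)$ is contractible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:periods}]
If $\rho$ lies in the image of $\pi_!$, we repeat the proof of Theorem~\ref{thm:CY}, with Proposition~\ref{prop:periods} for $r=1$ in place of Proposition~\ref{prop:volume}.

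Conversely, let $(J,\omega,\Omega)$ be a Calabi--Yau structure in the given homotopy class, with $[\omega]=\kappa$. Its frame bundle, together with that of $L$, is isomorphic to $P$. We endow $P$ with the Levi-Civita connection and with a connection on $L$ whose Chern form is $\omega/t$. The associated Chern--Simons forms $\sigma_j\in\Omega^{2j-1}(P)$, for $1\leq j\leq n$, satisfy
\[ d\sigma_1=\pi^*\omega/t,\qquad d\sigma_j=\pi^*c_j\quad(j\geq2), \]
where $c_j$ is the $j$th Chern form of the metric. The forms $\omega$ and $c_j$ have types $(1,1)$ and $(j,j)$, so their products with $\Omega$ vanish. Hence
\[ \pi^*\Omega\wedge\sigma_1\wedge\dots\wedge\sigma_n \]
is closed. On each fiber, the $\sigma_j$ represent the primitive generators of $H^*(U(1)\times SU(n);\R)$, so their product has non-zero integral. The fiber integral of the displayed form is thus a non-zero constant multiple of $\Omega$.

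Finally, let $n\leq4$ and let $S(L)$ be the circle bundle of $L$. The map $P\to S(L)$ is $3$-connected on fibers, so \eqref{eq:image} gives $\mathcal I(P)=\mathcal I(S(L))$. By the Gysin sequence, this is the kernel of multiplication by $c_1(L)$.
\end{proof}

\end{document}
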